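\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\ee{{\mathbf e}}
\def\HH{{\mathcal H}}
\def\Cat{\mathrm{Cat}}
\def\reg{\mathrm{reg}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Cyclic sieving via the discriminant matrix]
{Cyclic sieving of noncrossing partitions via the discriminant matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, uniform proof of the Bessis--Reiner cyclic sieving theorem
for well-generated complex reflection groups, by identifying noncrossing
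partitions with the points at which the discriminant matrix is idempotent.
The Catalan formula for their number is obtained rather than assumed.
\end{abstract}

\maketitle

\section{Introduction}

This note gives a direct proof of Theorem~\ref{main}, which is due to Bessis
and Reiner \cite{BR}. We begin with the notation needed to state it.

Let $W\subset GL(V)$, with $V=\CC^n$, be a finite irreducible complex
reflection group that is {\it well-generated}: some $n$ members of its set
$R$ of reflections generate it. Write $d_1\le\cdots\le d_n=h$ for the degrees
of its basic invariants, and put
$$
\Cat(W,q):=\prod_{i=1}^n\frac{1-q^{h+d_i}}{1-q^{d_i}}.
$$
Let $V^{\reg}$ be the complement of the reflecting hyperplanes. Fix a
{\it Coxeter element} $c\in W$, so that $cv=\zeta v$ for some $v\in V^{\reg}$
and some primitive $h^{th}$ root of unity $\zeta$. If $\ell_R(w)$ is the least
number of reflections with product $w$, then the set of {\it noncrossing
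partitions}
$$
NC(W):=\{w\in W:\ \ell_R(w)+\ell_R(w^{-1}c)=n\}
$$
is stable under conjugation by $c$.

\begin{theorem}\label{main}
The triple $(NC(W),\Cat(W,q),\langle c\rangle)$ exhibits the cyclic sieving
phenomenon of \cite{RSW}. That is, $\Cat(W,q)$ lies in $\ZZ[q]$, and for
every integer $i$,
$$
|\{w\in NC(W):\ c^iwc^{-i}=w\}|=\Cat(W,\zeta^i).
$$
\end{theorem}

The proof in \cite{BR} passes to the centralizer $W'$ of $c^i$ and has three
inputs. Results of Springer and Lehrer--Springer show that $W'$ is again
well-generated. The formula $|NC(W')|=\Cat(W',1)$ is quoted from work done
type by type, partly by computer. Finally, the equality $NC(W)\cap W'=NC(W')$
is deduced from Bessis's theory of simple elements in braid groups
\cite{Bessis}; the authors ask for an easier proof of its harder inclusion.
Generalizations of Theorem~\ref{main} were later established through the
classification, the last cases by Krattenthaler and M\"uller \cite{KM}. For
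real groups, the case $i=0$ also follows from the Hecke algebra computations
of \cite{GLTW}.

The proof below uses none of these results. There is a natural $n\times n$
matrix $M$ of polynomials on $V/W\cong\CC^n$, and we show that $NC(W)$ is in
bijection with the points where $M^2=M$. The last column of this matrix
equation already cuts out these points, each with multiplicity one. It
consists of $n$ equations of degrees $h+d_i$ in variables of degrees $d_i$,
so the theorem becomes an equivariant form of B\'ezout's theorem. We quote
only standard invariant theory and the classical theory of compact Riemann
surfaces. The classification enters only through the Orlik--Solomon relation
between degrees and codegrees, which \cite{BR} also uses.

Several ideas come from earlier work. The normal form of $M$ is due to Saito
\cite{Saito} for real groups and to Bessis \cite{Bessis04,Bessis} in general.
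Labelling points of $V/W$ by monodromy is Bessis's construction, extending
Looijenga's \cite{Looijenga}. Our bijection is essentially the two-point case
of Bessis's {\it trivialization theorem}, whose proof relies on a prior count
of reflection factorizations (see \cite[\S1]{DouLL}). Douvropoulos
\cite{DouCSP} proved cyclic sieving for such factorizations by letting
scalars act on a fibre of the Lyashko--Looijenga map, and in \cite{DouLL} he
proposed this geometry as a route to counting $NC(W)$. Deforming a homogeneous
system of parameters to a finite set with a cyclic action is the strategy of
Armstrong, Reiner and Rhoades \cite{ARR}. What we add is a direct construction
of the inverse of the labelling (Subsection~\ref{inverse}), and an explicit
system of equations together with a proof that its solutions are simple
(Subsection~\ref{simple}).\footnote{We have not been able to consult the
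recent preprint \cite{Chataland}, which cites \cite{BR}, and we make no
comparison with it.}

Section~\ref{background} collects the background, Section~\ref{proof}
contains the proof, and Section~\ref{remarks} records two consequences and a
question.

\tableofcontents

\section{Background and notation}\label{background}

\subsection{Invariants, degrees, codegrees}

Choose homogeneous generators $f_1,\dots,f_n$ of $\CC[V]^W$ with
$\deg f_i=d_i$, and let $f=(f_1,\dots,f_n):V\to\CC^n$. The following facts
hold for all complex reflection groups; see \cite{LT} and
\cite[Chapter~6]{OT}.

\begin{theorem}\label{standard}
\begin{enumerate}
\item[(i)] The map $f$ is finite, hence proper, and is surjective. Its fibres
are the $W$-orbits, and $df(a)$ is invertible if and only if $a\in V^{\reg}$.
\item[(ii)] The stabilizer of a point of $V$ is generated by the reflections
fixing that point.
\item[(iii)] The $W$-equivariant polynomial maps $V\to V$ form a free
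$\CC[V]^W$-module with a homogeneous basis $\theta_1,\dots,\theta_n$. The
vectors $\theta_1(a),\dots,\theta_n(a)$ are independent if and only if
$a\in V^{\reg}$.
\end{enumerate}
\end{theorem}

Thus $f$ is a Galois covering with group $W$ away from the
{\it discriminant} $\HH:=f(V\setminus V^{\reg})$. The numbers
$\deg\theta_j-1$ are the {\it codegrees}, and well-generation is used only
through the next statement.

\begin{theorem}[Orlik--Solomon \cite{OS}]\label{duality}
For irreducible well-generated $W$, the $\theta_j$ can be numbered so that
$\deg\theta_j=h-d_j+1$.
\end{theorem}

By Schur's lemma only one $\theta_j$ is linear, so $d_i<h$ for $i<n$. Also
$d_1\ge2$, since there is no nonzero invariant linear form.

Give the coordinate $x_i$ of $\CC^n$ degree $d_i$, write
$\lambda\star x:=(\lambda^{d_1}x_1,\dots,\lambda^{d_n}x_n)$, and let
$\ee:=(0,\dots,0,1)$, regarded as a column vector.

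\subsection{The Coxeter element}

As in \cite{RRS}, a field automorphism lets us assume that
$$
\zeta=\exp(2\pi\sqrt{-1}/h).
$$
Indeed, choose an automorphism $\sigma$ of $\CC$ taking $\zeta$ to this value
and apply it to matrix entries. This preserves reflections, regular vectors,
irreducibility and degrees, so it identifies $NC(W)$ equivariantly with
$NC(\sigma W)$. The theorem for $\sigma W$ then says that
$\sigma(\Cat(W,\zeta^i))$ is the required integer, and $\sigma$ fixes integers.

Next we recall some observations of Springer \cite{Springer}. Since $v$ has
trivial stabilizer, $c$ has order $h$. From
$f_i(v)=f_i(cv)=\zeta^{d_i}f_i(v)$ we get $f_i(v)=0$ for $i<n$. Since
$f(v)\ne0$, we may rescale $v$ so that
$$
f(v)=-\ee.
$$
Differentiating $f_i\circ c=f_i$ gives
$df_i(v)\circ c=\zeta^{1-d_i}df_i(v)$. The $df_i(v)$ are a basis of $V^*$ and
$2\le d_i\le h$, so
\begin{equation}\label{nofixed}
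V^c=0.
\end{equation}

\section{Proof of Theorem~\ref{main}}\label{proof}

After normalizing the matrix $M$, we deduce the theorem from two lemmas.
Lemma~\ref{bijection} identifies $NC(W)$ with a subset of $\CC^n$, and
Lemma~\ref{equations} gives equations for that subset.

\subsection{A lemma on the discriminant matrix}

The function $a\mapsto df_i(a)(\theta_j(a))$ is $W$-invariant, so it equals
$M_{ij}(f(a))$ for a homogeneous polynomial $M_{ij}$ of degree $h+d_i-d_j$.
The {\it discriminant matrix} is $M=(M_{ij})$.

\begin{lemma}\label{matrix}
For a suitable choice of the $\theta_j$, the following hold.
\begin{enumerate}
\item[(a)] $M(x)$ is singular if and only if $x\in\HH$.
\item[(b)] If $w\in W$ fixes $a\in V$, then $\rank M(f(a))\le\dim V^w$.
\item[(c)] For $x\in\HH$, each column of $M(x)$ is the velocity of a curve in
$\HH$ through $x$.
\item[(d)] $M(x+t\ee)=M(x)+tI$ for all $x\in\CC^n$ and $t\in\CC$.
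\end{enumerate}
In particular, $x-t\ee\in\HH$ exactly when $t$ is an eigenvalue of $M(x)$.
\end{lemma}

\begin{proof}
Part (a) follows from Theorem~\ref{standard}. If $w$ fixes $a$, then it fixes
every $\theta_j(a)$, which gives (b). Taking $w$ to be a reflection shows
that the curve $\varepsilon\mapsto f(a+\varepsilon\theta_j(a))$ stays in
$\HH$, which gives (c).

The degrees of the entries of $M$ lie strictly between $0$ and $2h$. Hence
$M=x_nA+B$, where $A$ and $B$ involve only $x_1,\dots,x_{n-1}$ and $B(0)=0$.
Since $A_{ij}$ has degree $d_i-d_j$, the determinant of $A$ is constant. It is
nonzero because $-A(0)=M(f(v))$ is invertible. So $A^{-1}$ is a polynomial
matrix, again with entries of degrees $d_i-d_j$. Replacing $\theta_j$ by
$\sum_k\theta_k\,(A^{-1})_{kj}(f)$ replaces $M$ by $x_nI+BA^{-1}$, and (d)
follows.
\end{proof}

\subsection{Body of the proof and the two main lemmas}

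Define
$$
Z:=\{x\in\CC^n:\ \text{every eigenvalue of }M(x)\text{ is $0$ or $1$}\},
\qquad \tau(x):=\zeta\star x.
$$
By homogeneity $M(\lambda\star x)$ is conjugate to $\lambda^hM(x)$, so $\tau$
permutes $Z$.

\begin{lemma}\label{bijection}
There is a bijection $Z\to NC(W)$ carrying $\tau$ to $w\mapsto c^{-1}wc$.
Moreover, $M(x)^2=M(x)$ for every $x\in Z$.
\end{lemma}

\begin{lemma}\label{equations}
The map $\xi:=(M^2-M)\ee:\CC^n\to\CC^n$ has zero set $Z$, and $d\xi$ is
invertible at each point of $Z$. The map $\mu:=M^2\ee$ vanishes only at the
origin.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
The component $\mu_i$ is homogeneous of degree $h+d_i$, and $\xi_i-\mu_i$ has
the smaller degree $d_i$. By Lemma~\ref{equations}, the $\mu_i$ are a
homogeneous system of parameters for $P:=\CC[x_1,\dots,x_n]$. Hence $P$ is a
free $\CC[\mu_1,\dots,\mu_n]$-module with a homogeneous basis
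$b_1,\dots,b_N$, and comparing Hilbert series gives
$$
\sum_k q^{\deg b_k}=\Cat(W,q).
$$
The products $\xi_1^{m_1}\cdots\xi_n^{m_n}b_k$ are a $\CC$-basis of $P$,
because their top-degree parts are. Those with $(m_1,\dots,m_n)\neq0$ span
the ideal $(\xi_1,\dots,\xi_n)$, so the $b_k$ are a basis of the quotient by
this ideal. By Lemma~\ref{equations}, that quotient is the ring of all
functions on the finite set $Z$.

Now compute the trace of $\tau^i$ on this ring in two ways. In the basis of
indicator functions, it is the number of points of $Z$ fixed by $\tau^i$. In
the basis $b_k$, it is $\sum_k\zeta^{i\deg b_k}=\Cat(W,\zeta^i)$.
Lemma~\ref{bijection} completes the proof.
\end{proof}

\begin{example}
For the dihedral group of order $2h$, with $h\ge3$, one may take
$$
M=\begin{pmatrix}x_2&\frac2h x_1\\[2pt] \frac h2x_1^{h-1}&x_2\end{pmatrix}.
$$
Then $Z$ consists of $(0,0)$, $(0,1)$ and the $h$ points $(x_1,\frac12)$ with
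$x_1^h=\frac14$. They correspond to $c$, the identity and the $h$ reflections,
and $\tau$ multiplies $x_1$ by $\zeta^2$.
\end{example}

\subsection{From points to noncrossing partitions}\label{label}

For $j=0,1$, let $D_j$ be the open disc of radius $\frac13$ about $j$. Fix a
loop $\gamma_j$ in $\CC\setminus(D_0\cup D_1)$, based at $2$, which follows a
path (its {\it tail}) to $D_j$, circles $D_j$ once counterclockwise, and
returns along the tail. Choose the tails so that $\gamma_0$ followed by
$\gamma_1$ is homotopic to the counterclockwise circle $|t|=2$.

We will repeatedly use the following remark. A bounded, finitely-valued
holomorphic function on a punctured disc has a Puiseux expansion. So it has a
limit at the centre, and {\it this limit is unchanged by continuation around
the centre}.

Suppose that the eigenvalues of $M(x)$ lie in $D_0\cup D_1$. We lift the line
$x-t\ee$ to $V$. By the inverse function theorem at $v$, there is a
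holomorphic $y(s)$, defined for small $s$, with $y(0)=v$ and
$f(y(s))=s\star x-\ee$. Put $F_x(t):=y(s)/s$, where $s=t^{-1/h}$ is positive
for large real $t$. Then
\begin{equation}\label{lift}
f(F_x(t))=x-t\ee,
\end{equation}
and near infinity
\begin{equation}\label{infinity}
F_x(t)=t^{1/h}v+(\text{a convergent power series in }t^{-1/h}).
\end{equation}
The other lifts of the line are the $wF_x$ with $w\ne1$, and they have leading
coefficient $wv\neq v$. So \eqref{lift} and \eqref{infinity} characterize
$F_x$.

By Lemma~\ref{matrix}, $F_x$ continues along all paths avoiding the
eigenvalues of $M(x)$, and it stays bounded for bounded $t$ since $f$ is
proper. Continue it along the real axis to $t=2$. Continuation around
$\gamma_j$ then turns $F_x$ into $w_jF_x$ for some $w_j=w_j(x)\in W$, and
$w_j(x)$ is locally constant in $x$ by continuity of path lifting.
Continuation around a large circle multiplies the leading term in
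\eqref{infinity} by $\zeta$. Thus $w_0w_1v=\zeta v=cv$, whence
$$
w_0w_1=c.
$$
The function $\zeta c^{-1}F_x$ satisfies \eqref{lift} and \eqref{infinity}
for the point $\tau x$. It therefore equals $F_{\tau x}$, and
\begin{equation}\label{equivariance}
w_0(\tau x)=c^{-1}w_0(x)\,c.
\end{equation}

We claim that $w_0(x)\in NC(W)$ when $x\in Z$. Let $k_j$ be the algebraic
multiplicity of $j$ as an eigenvalue of $M(x)$, so that $k_0+k_1=n$. The
pairwise intersections of reflecting hyperplanes have dimension $n-2$, so a
generic line parallel to $\ee$ misses their images under $f$. Move $x$
slightly onto such a line; this does not change the $w_j$. Now $\gamma_j$ is
homotopic to a product of at most $k_j$ loops, each circling a single
eigenvalue. By the remark above, the monodromy of each such loop fixes a point
of $V$ lying on exactly one reflecting hyperplane. By
Theorem~\ref{standard}(ii), it is a reflection or the identity. Hence
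$\ell_R(w_j)\le k_j$, and \eqref{nofixed} gives
$$
n=\codim V^c\le\ell_R(w_0)+\ell_R(w_1)\le k_0+k_1=n.
$$
This proves the claim.

\subsection{From noncrossing partitions to points}\label{inverse}

Given $w\in NC(W)$, put $w_0:=w$ and $w_1:=w^{-1}c$. We have
$\codim V^{w_j}\le\ell_R(w_j)$ and $V^{w_0}\cap V^{w_1}\subset V^c=0$, so
\begin{equation}\label{directsum}
V=V^{w_0}\oplus V^{w_1}.
\end{equation}
The plan is to construct the lift first and to recover the line from it.

\begin{proposition}\label{riemann}
There is exactly one $V$-valued holomorphic germ $F$ along $[2,\infty)$ such
that
\begin{enumerate}
\item[(i)] $F$ continues along all paths in $\CC\setminus\{0,1\}$, and
continuation around $\gamma_j$ turns it into $w_jF$;
\item[(ii)] its branches are bounded near $0$ and $1$;
\item[(iii)] it has an expansion of the form \eqref{infinity}.
\end{enumerate}
\end{proposition}

\begin{proof}
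Let $\Gamma:=\langle w_0,w_1\rangle$. Let $t:\Sigma\to\PP^1$ be the compact
connected Galois cover with group $\Gamma$, unbranched outside
$\{0,1,\infty\}$, in which the lift of $\gamma_j$ from a base point $p_0$ ends
at $w_jp_0$. The lift of $[2,\infty]$ from $p_0$ ends at a point $p$ with
stabilizer $\langle c\rangle$. At $p$ the function $s=t^{-1/h}$ is a local
coordinate, and $s\circ c=\zeta^{-1}s$. Conditions (i)--(iii) say that $F$ is
a $\Gamma$-equivariant meromorphic map $\Sigma\to V$, with poles only on the
orbit of $p$, such that $F-v/s$ is holomorphic at $p$.

The difference of two solutions is holomorphic on $\Sigma$, hence constant.
This constant is fixed by $c$, so it is zero by \eqref{nofixed}.

For existence, take a meromorphic $1$-form $\alpha$ on $\Sigma$ whose only
pole is at $p$, with principal part $d(1/s)$. (Riemann--Roch supplies a form
whose only pole is a double pole at $p$, and its residue vanishes by the
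residue theorem; see \cite{Forster}.) The $V$-valued form
$$
\omega:=\frac1h\sum_{g\in\Gamma}\big((g^{-1})^*\alpha\big)\,gv
$$
satisfies $g^*\omega=g\omega$ and has poles only on the orbit of $p$. The
terms with a pole at $p$ are the $h$ terms with $g\in\langle c\rangle$. Since
$cv=\zeta v$ and $(1/s)\circ c^{-1}=\zeta^{-1}/s$, their principal parts are
equal, and $\omega-d(v/s)$ is holomorphic at $p$.

A primitive $\Phi$ of $\omega$ along $[2,\infty)$ therefore satisfies (iii).
Continuation around $\gamma_j$ turns it into $T_j\Phi$, where $T_j$ is an
affine transformation of $V$ with linear part $w_j$. Since $\omega$ is
holomorphic over $j$, the function $\Phi$, continued along the tail of
$\gamma_j$, has a Puiseux expansion at $j$. Its limit $a_j$ there is fixed by
$T_j$. So $T_j$ fixes all of $a_j+V^{w_j}$. By \eqref{directsum}, the affine
subspaces $a_0+V^{w_0}$ and $a_1+V^{w_1}$ meet in a point $a$. Then
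$F:=\Phi-a$ satisfies (i)--(iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{bijection}]
Let $w\in NC(W)$, and let $F$ be as in Proposition~\ref{riemann}. By (i) and
(ii), each $f_i(F(t))$ is an entire function of $t$. By (iii),
$t^{-d_i/h}f_i(F(t))\to f_i(v)$ as $t\to\infty$. Since $d_i<h$ for $i<n$ and
$f_n(v)=-1$, Liouville's theorem gives
$$
f(F(t))=x-t\ee
$$
for some $x\in\CC^n$. The limit of $F$ at $j$, taken along the tail of
$\gamma_j$, is fixed by $w_j$ and lies over $x-j\ee$. So
Lemma~\ref{matrix}(b),(d) and \eqref{directsum} give
$$
\rank M(x)+\rank(M(x)-I)\le\dim V^{w_0}+\dim V^{w_1}=n.
$$
Hence $M(x)$ is idempotent, and in particular $x\in Z$. Moreover $F=F_x$, so
$w_0(x)=w$.

If $x'\in Z$ also has $w_0(x')=w$, then $F_{x'}$ satisfies (i)--(iii). Thus
$F_{x'}=F$, and $x'=x$ by \eqref{lift}. So $x\mapsto w_0(x)$ is a bijection
$Z\to NC(W)$, and $M$ is idempotent at every point of $Z$. Equivariance is
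\eqref{equivariance}.
\end{proof}

\subsection{The equations and their simple zeros}\label{simple}

Lemma~\ref{equations} comes from a chain rule for the eigenvalues of $M$.
Recall that if $\varphi$ is holomorphic near the eigenvalues of $M(x)$, then
the matrix $\varphi(M)$ is defined and holomorphic near $x$.

\begin{proposition}\label{chain}
Wherever $\varphi$ and $\psi$ are holomorphic near the eigenvalues of $M$,
the derivative of $\tr\psi(M)$ along the vector field $\varphi(M)\ee$ is
$\tr\big(\varphi(M)\psi'(M)\big)$.
\end{proposition}

\begin{proof}
By continuity we may work on the dense open set where the number of distinct
eigenvalues of $M$ is largest. There each eigenvalue is locally a holomorphic
function $u$, of constant multiplicity, and $u(x+t\ee)=u(x)+t$. So
$du(\ee)=1$, and the row vector $du$ is constant along lines parallel to
$\ee$. Near the point $x-u(x)\ee$, the discriminant is the hypersurface
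$u=0$. Lemma~\ref{matrix}(c),(d), applied at that point, give
$$
du\cdot(M(x)-u(x)I)=0.
$$
Thus $du$ is a left eigenvector of $M$, and $du(\varphi(M)\ee)=\varphi(u)$.
Multiply by $\psi'(u)$ and sum over the eigenvalues, with multiplicities.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{equations}]
Suppose that $\varphi$ is a polynomial and $\varphi(M(x))\ee=0$. By
Proposition~\ref{chain}, $\sum_u\varphi(u)\psi'(u)=0$ for every polynomial
$\psi$, the sum being over the eigenvalues of $M(x)$ with multiplicities.
Hence $\varphi$ vanishes at each eigenvalue. Taking $\varphi(u)=u^2-u$ and
$\varphi(u)=u^2$, we see that all zeros of $\xi$ and of $\mu$ lie in $Z$.
By Lemma~\ref{bijection}, $\xi$ vanishes on $Z$ and $Z$ is finite. The zero
set of $\mu$ is then finite and stable under every scaling
$x\mapsto\lambda\star x$, so it contains only the origin.

It remains to show that $d\xi(z)$ is invertible for $z\in Z$. From now on let
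$\varphi(u):=u-j$ on $D_j$, for $j=0,1$. Then $u^2-u=\beta(u)\varphi(u)$ with
$\beta$ holomorphic and nowhere zero on $D_0\cup D_1$. Near $z$ we thus have
$\xi=\beta(M)\eta$, where $\beta(M)$ is invertible and $\eta:=\varphi(M)\ee$.
So $\eta(z)=0$, and it suffices to prove that $d\eta(z)$ is invertible. We do
so by showing that the flow of $-\eta$ contracts a neighbourhood of $z$.

Put $\pi_k:=\tr\varphi(M)^k$ for $1\le k\le n$, and
$\rho:=\sum_k|\pi_k|^2$. By Newton's identities, $\rho$ vanishes only where
$\varphi(M)$ is nilpotent, that is, on $Z$. Choose a small closed ball $K$
about $z$ on which $\rho$ vanishes only at $z$, and let $U\subset K$ be the
neighbourhood of $z$ on which $\rho<\min_{\partial K}\rho$. Since
$\varphi'=1$, Proposition~\ref{chain} says that the derivative of $\pi_k$
along $\eta$ is $k\pi_k$. So the flow $\Psi_r$ of $-\eta$ satisfies
$$
\rho\circ\Psi_r\le\exp(-2r)\,\rho\qquad(r\ge0)
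$$
as long as it stays in $K$. Trajectories starting in $U$ therefore never reach
$\partial K$, and the holomorphic maps $\Psi_r$ converge to $z$ uniformly on
$U$ as $r\to+\infty$. By Cauchy's estimates,
$$
d\Psi_r(z)=\exp(-r\,d\eta(z))\longrightarrow0,
$$
so $d\eta(z)$ has no kernel.
\end{proof}

Both lemmas are now proved, and with them Theorem~\ref{main}.

\section{Remarks and a further question}\label{remarks}

\subsection{Two consequences}
The case $i=0$ of Theorem~\ref{main} is the formula
$|NC(W)|=\prod_i(h+d_i)/d_i$, which has thus been derived uniformly from
Theorem~\ref{duality}. Also, Subsection~\ref{inverse} used nothing about $w$
beyond \eqref{directsum}. Together with Subsection~\ref{label}, it shows that
$NC(W)$ is exactly the set of $w\in W$ with $V=V^w\oplus V^{w^{-1}c}$.

\subsection{Flat structures}
In the flat structure on $V/W$ \cite{Saito,KMS}, the matrix $M$ represents
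multiplication by the Euler field $E$, and $\ee$ is the unit. So $\xi$ is
$E\circ E-E$, and Proposition~\ref{chain} is the familiar description of the
powers of $E$ in canonical coordinates \cite{Dubrovin}. This explains the
choice of $\xi$, although the proof does not use the flat structure.

\subsection{Fuss--Catalan numbers}
The two conjectures on $m$-divisible noncrossing partitions in
\cite[\S6]{BR}, whose proofs were completed in \cite{KM}, concern cyclic
groups of orders $mh$ and $(m+1)h$. The vector fields $(M^{m+1}-M)\ee$ and
$(M^{m+1}-I)\ee$ have components of degrees $mh+d_i$, and their zero sets
carry scalar actions of cyclic groups of just these orders. We have not
worked out the comparison of the actions.

\begin{question}
Does the argument of Section~\ref{proof}, applied to these two vector fields,
give uniform proofs of both conjectures?
\end{question}

\end{document}
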